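\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\lam}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\bOm}{\bar\Omega}
\newcommand{\ba}{\bar a}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\andf}{\quad\hbox{and}\quad}
\newcommand{\with}{\quad\hbox{with}\quad}
\newcommand{\eqd}{\overset{\rm def}{=}}
\DeclareMathOperator{\re}{Re}
\newtheorem{Def}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
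\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[3-D steady Prandtl equations near Falkner--Skan flows]
{Global small analytic solutions and breakdown for the three-dimensional steady Prandtl equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional steady Prandtl equations with outer flow $x^m$, $m\geq0$, for inflow
data which are close to the Falkner--Skan profile and analytic in the spanwise variable. We find a
number $m_c\in\,]0,1/7[$ such that all small perturbations give global solutions if and only if
$m>m_c$. In that case we obtain the optimal downstream decay rate. For $0\leq m\leq m_c$, arbitrarily
small cross flows destroy the attached boundary layer at a finite distance, although the pressure
gradient is not adverse. For the Blasius flow we determine the exact order of this distance.
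\end{abstract}

\maketitle

\section{Introduction}\label{sect1}

This paper is concerned with the downstream behavior of the three-dimensional steady Prandtl system
in the region $x>1$, $y>0$, $z\in\T\eqd\R/2\pi\Z$:
\begin{equation}\label{Pr}
\left\{\begin{array}{l}
u\p_xu+v\p_yu+w\p_zu-\p_y^2u=UU',\\
u\p_xw+v\p_yw+w\p_zw-\p_y^2w=0,\\
\p_xu+\p_yv+\p_zw=0,\\
(u,v,w)|_{y=0}=0,\quad \lim_{y\to+\infty}(u,w)=(U(x),0),\\
(u,w)|_{x=1}=(u_0,w_0).
\end{array}\right.
\end{equation}
Here $u,v,w$ are the streamwise, normal and spanwise velocities, and $x$ plays the role of time.
The outer flow is the wedge flow $U(x)=x^m$ with $m\geq0$. Set $\ka\eqd\frac{m+1}2$ and
$\be\eqd\frac{2m}{m+1}$. The system has the Falkner--Skan solution $w=0$,
$u=\bar u\eqd x^mf'(\sqrt\ka\,x^{\ka-1}y)$, where
\begin{equation}\label{FS}
f'''+ff''+\be(1-f'^2)=0,\qquad f(0)=f'(0)=0,\qquad f'(+\infty)=1.
\end{equation}
For each $\be\geq0$, the problem \eqref{FS} has exactly one solution with $0<f'<1$ on $]0,\infty[$,
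and this solution satisfies $f''>0$ on $[0,\infty[$ (see \cite[Chapter XIV]{Ha}). The case $m=0$
is the Blasius flow over a flat plate.
\smallskip

In two dimensions, that is, when $w=0$, the downstream behavior is well understood. Oleinik \cite{OS}
proved global existence whenever the pressure gradient is not adverse, and Serrin \cite{Se} proved
that the Falkner--Skan profiles attract her solutions. Convergence rates were obtained in
\cite{GZ,Iy20,JLY} for $m=0$ and by Iyer \cite{Iy24} for all $m\geq0$. Separation, as constructed by
Dalibard and Masmoudi \cite{DM}, requires an adverse pressure gradient.
\smallskip

In three dimensions there is no diffusion in $z$, and $v$ loses one $z$ derivative. Well-posedness in
this setting is the third open problem in the book of Oleinik and Samokhin \cite{OS}. The unsteady
system is locally well posed for analytic data \cite{SC} and for Gevrey data \cite{LMY}, and small
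Gevrey solutions have a long lifespan \cite{PX}. Its linearization is in general ill posed in Sobolev
spaces \cite{LWY}. For the steady system, the closest result to ours is due to Shen, Wang and Yang
\cite{SWY}. For a constant outer flow, they proved that a class of two-dimensional layers containing
the Blasius flow is stable under three-dimensional perturbations of finite regularity. Their theorem
holds on any bounded rectangle of the wall, and the smallness condition depends on the size of the
rectangle. To our knowledge, it was not known for any $m\geq0$ whether small three-dimensional
perturbations of fixed size can be continued to $x=+\infty$.

The physics literature indicates that the answer depends on $m$. Luchini \cite{Lu} found that the
linearization of \eqref{Pr} at the Blasius flow has a mode which grows algebraically, with numerical
exponent $0.213$. Tumin \cite{Tu} extended this linear theory to the Falkner--Skan family. Formal and
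numerical studies of nonlinear cross flows near a plane of symmetry can be found in \cite{GLC,HDS}.
\smallskip

Our approach to existence comes from the work of N. Liu and P. Zhang \cite{LZ} on the unsteady MHD
boundary layer system, which follows Paicu and Zhang \cite{PZ} and Ignatova and Vicol \cite{IV}.
One combines the velocity with its primitive so as to obtain an unknown which decays quickly in a
Gaussian weighted norm. This decay then controls the analytic band for all time, through the method
of Chemin \cite{Ch}. We use this strategy, but none of the theorems of those papers. Our purpose is to
decide the global existence question for \eqref{Pr} for every $m\geq0$.
\smallskip

For a solution with $u>0$ in $y>0$, we take the primitive of $u$ as normal coordinate, in the manner
of von Mises, and we set
\begin{equation}\label{change}
t\eqd\ka\log x,\qquad \psi\eqd\frac{\sqrt\ka}{x^{\ka}}\int_0^yu\,dy',\qquad
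a\eqd\frac u{x^m},\qquad q\eqd\frac{xw}{\ka u}.
\end{equation}
Since $v=-\int_0^y(\p_xu+\p_zw)\,dy'$, the chain rule gives, in the variables $(t,\psi,z)$,
\begin{equation}\label{chain}
\begin{gathered}
u\p_x+v\p_y+w\p_z=\frac{\ka u}x\,D,\qquad \p_y^2=\frac{\ka u}x\,\p_\psi(a\p_\psi\,\cdot\,),\\
D\eqd\p_t+(V-\psi)\p_\psi+q\p_z,\qquad V\eqd-\int_0^\psi\p_zq\,d\psi'.
\end{gathered}
\end{equation}
From now on $\p_z$ is taken at fixed $(t,\psi)$. The system \eqref{Pr} becomes
\begin{equation}\label{eqs1}
\left\{\begin{array}{l}
Da=\p_\psi(a\p_\psi a)+\be(1-a^2)/a,\\
D(aq)=\p_\psi\bigl(a\p_\psi(aq)\bigr)+(2-2\be)aq.
\end{array}\right.
\end{equation}
We also use the coordinate $s\geq0$ defined by $\psi=f(s)$, and we write
$$
j(s)\eqd f'(s)\eqd\ba(\psi),\qquad F(s)\eqd\int_0^sf\,ds',\qquad \al\eqd f''(0).
$$
The Falkner--Skan flow is $(a,q)=(\ba,0)$. Our unknowns are $q$ and
\begin{equation}\label{defr}
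r\eqd\log(a/\ba).
\end{equation}
Their values at $t=0$ are denoted by $(r_0,q_0)$. To first order in $\tilde u=u-\bar u$, one has
$\bar ur=\tilde u-\frac{\p_y\bar u}{\bar u}\int_0^y\tilde u\,dy'$. Thus $r$ is the counterpart for
\eqref{Pr} of the combination used in \cite{LZ,PZ}. Its linearization is the good unknown of
\cite{Iy24,IM}.

\begin{Def}\label{def1}
For functions of $s\in\R_+$, we define the Hilbert spaces $X,Y,Z$ by
$$
\|\phi\|_X^2\eqd\int_0^\infty j^{\frac32}e^F|\phi|^2ds,\quad
\|\phi\|_Y^2\eqd\|\phi\|_X^2+\|j^{-\frac12}\phi'\|_X^2,\quad
\|\phi\|_Z^2\eqd\|\phi\|_Y^2+\|j^{-1}\phi''\|_X^2.
$$
If $\phi=\sum_{\xi\in\Z}\hat\phi(s,\xi)e^{i\xi z}$, we put
$\|\phi\|_\de\eqd\sum_\xi e^{\de|\xi|}\|\hat\phi(\cdot,\xi)\|_Y$. A solution of \eqref{eqs1} is called
analytic on $[0,T]$ if, for some $\de'>0$,
$$
\sum_{\xi\in\Z}e^{\de'|\xi|}\|(\hat r,\hat q)(\xi)\|_{H^1(0,T;X)\cap L^2(0,T;Z)\cap C([0,T];Y)}<\infty.
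$$
\end{Def}

Non-existence will be proved in the following class, which involves no analyticity.

\begin{Def}\label{def2}
A solution of \eqref{Pr} is called attached on $[1,x_1]$ if, for some $C>0$:
\begin{itemize}
\item[(a)] $u,w$ are continuous up to $x=1$. For $x>1$ and $y\geq0$, they are $C^1$, and
$\p_y^2u$, $\p_y^2w$, $v$, $\p_yv$ are continuous.
\item[(b)] $C^{-1}\min(y,1)\leq u\leq C\min(y,1)$, and $u-U\to0$ uniformly as $y\to\infty$.
\item[(c)] As functions of $(t,\psi,z)$, $w$ and $\p_zw$ are continuous up to $t=0$ and bounded by
$Cu(1+\psi)^{-2}$. The derivatives $\p_t,\p_\psi,\p_\psi^2$ of $\p_zw$ are continuous for $t,\psi>0$.
\end{itemize}
On a half-open interval, the words attached and analytic refer to each compact initial subinterval.
\end{Def}

The quantity which governs the analytic band is the eigenvalue
\begin{equation}\label{deflam}
\lam\eqd\inf_{g\in C_c^\infty(]0,\infty[)\setminus\{0\}}
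\frac{\int_0^\infty e^F|g'|^2\,ds}{\int_0^\infty e^Ff'|g|^2\,ds}.
\end{equation}
We denote by $g$ the positive eigenfunction, so that
\begin{equation}\label{eqg}
g''+fg'+\lam f'g=0,\qquad g(0)=0,\qquad g'(0)=1,
\end{equation}
and we set
\begin{equation}\label{defsig}
\s\eqd2-2\be-\lam\andf\ga\eqd\ka\s,\quad\hbox{so that}\quad e^{\s t}=x^\ga.
\end{equation}
The linearization of the second equation of \eqref{eqs1} has the solution $\ba q=e^{\s t}g(s)\sin z$.
This is the mode of Luchini and Tumin. We now state the existence theorem.

\begin{thm}\label{thm1}
There is $m_c\in\,]0,1/7[$ such that $\ga>0$ for $0\leq m<m_c$, $\ga=0$ for $m=m_c$, and $\ga<0$ for
$m>m_c$. For each $m\geq0$ and $\de>0$, there are $\e_0,c,C>0$ with the following property. Assume
$\|(r_0,q_0)\|_\de\leq\e\leq\e_0$, and let
$$
x_\e\eqd\left\{\begin{array}{ll}
+\infty&\hbox{if } m>m_c,\\
\exp(c\e^{-1/2})&\hbox{if } m=m_c,\\
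c\e^{-1/\ga}&\hbox{if } m<m_c.
\end{array}\right.
$$
Then \eqref{Pr} has a unique analytic solution on $[1,x_\e[$. This solution is attached, and
\begin{equation}\label{decay}
\|(r,q)(\ka\log x)\|_{\de/2}\leq C\e x^\ga\qquad\hbox{for } 1\leq x<x_\e.
\end{equation}
\end{thm}

The second theorem shows that the condition $m>m_c$ for global existence is necessary.

\begin{thm}\label{thm2}
Let $0\leq m\leq m_c$ and $\e>0$. Assume that, on the line $z=0$,
\begin{equation}\label{data}
r_0=q_0=0\andf f'\p_zq_0\leq-\e g.
\end{equation}
Then \eqref{Pr} has no attached solution on $[1,\infty[$. If $m=0$ and $\e\leq1$, it has no attached
solution on $[1,C\e^{-1/\ga}]$, where $C$ is an absolute constant.
\end{thm}

\begin{rmk}
\begin{itemize}
\item[(1)] By \eqref{gbound} below, the data
$$
u_0=\bar u(1,y),\qquad w_0=-\e\,y\,e^{-\ka y^2/3}\sin z
$$
satisfy both $\|(r_0,q_0)\|_\de\leq C\e$ and \eqref{data} with $c\e$ in place of $\e$. For the Blasius
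flow, the maximal length of an attached solution with these data is therefore comparable to
$\e^{-1/\ga}$. In particular, in the periodic setting, no smallness condition independent of the length
can give stability of the Blasius flow.

\item[(2)] The estimate \eqref{decay} implies $|u/\bar u-1|+x|w/\bar u|\leq C\e x^\ga$. Its exponent is
optimal for every $m$, by \eqref{lower} at $\psi=0$. Lemma \ref{lem:eig} gives
$-2m<\ga<\frac{1-7m}4$. Theorem \ref{thm1} needs no symmetry, no monotonicity and no higher order
compatibility condition.

\item[(3)] Theorem \ref{thm2} does not identify which property in Definition \ref{def2} fails first.
For $0<m\leq m_c$, we do not obtain a quantitative upper bound for the breakdown distance.

\item[(4)] The mechanism behind Theorem \ref{thm2} is of Fujita type \cite{Fu}, with $m=m_c$ as the
critical case. Restricting the equations to a set where a tangential velocity vanishes is an idea of E
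and Engquist \cite{EE}. Weighted integrals with algebraically decaying weights were used for the
unsteady problem by Kukavica, Vicol and Wang \cite{KVW}. The two-point maximum principle of Section
\ref{sect6} goes back to Kruzhkov; see \cite{AC}.
\end{itemize}
\end{rmk}

Throughout the paper, $A\lesssim B$ means $A\leq CB$ with $C$ depending only on $m$ and $\de$, and
$A\simeq B$ means $A\lesssim B\lesssim A$. The scalar product of $X$ is $(\cdot|\cdot)_X$. A prime
denotes the derivative of a function of one variable. We regard $f,F,j,g$ as functions of $s$, and
$\ba,\bOm$ as functions of $\psi$. Finally, $\cI G(s)\eqd\int_0^sjG\,ds'$, so that $V=-\cI\p_zq$.

\section{Outline of the proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sect2}

In this section we reduce both theorems to four propositions. We first need some facts about the
eigenvalue problem. Let
$$
\nu\eqd\lam-1\andf\bOm(\psi)\eqd\int_s^\infty f'g\,ds'\with\psi=f(s).
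$$

\begin{lem}\label{lem:eig}
For each $\be\geq0$, one has $\frac12<\nu<1$ and
\begin{equation}\label{eqOm}
\ba\bOm''+\psi\bOm'+\nu\bOm=0,\qquad\bOm'(0)=0.
\end{equation}
As $\psi\to\infty$, $\log\bOm\sim-\psi^2/2$ and $\bOm'/\bOm\to-\infty$. Moreover, $\nu$ is a continuous
and strictly increasing function of $\be$.
\end{lem}

This lemma is proved at the end of the section. Since $\s=1-2\be-\nu$, it yields
\begin{equation}\label{gap}
-2\be<\min(\s,\s/2).
\end{equation}
Sections \ref{sect3}--\ref{sect5} are devoted to the following statement.

\begin{prop}\label{prop1}
There is $c_0=c_0(m,\de)>0$ with the following property. Let $T$ be a positive integer or $+\infty$,
and let $S\eqd\sum_{0\leq n<T}e^{\s n/2}$. If $\|(r_0,q_0)\|_\de\leq\e$ and $S^2\e\leq c_0$, then there is
a unique analytic solution for $0\leq t<T$. It is attached, and
$\|(r,q)(t)\|_{\de/2}\lesssim\e e^{\s t}$.
\end{prop}

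\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{lem:eig}, $\s$ is continuous and strictly decreasing in $\be$, positive at $\be=0$ and
negative at $\be=1/4$. It thus has a unique zero $\be_c\in\,]0,1/4[$, and we put
$m_c\eqd\be_c/(2-\be_c)\in\,]0,1/7[$. If $\s<0$, we apply Proposition \ref{prop1} with $T=\infty$. If
$\s=0$, then $S=T$, and if $\s>0$, then $S^2\simeq e^{\s T}$. In these two cases we take the largest
integer $T$ such that $S^2\e\leq c_0$.
\end{proof}

In the next three propositions, we consider an attached solution whose data satisfy \eqref{data}. All
functions are restricted to $z=0$, and we set
\begin{equation}\label{defb}
b\eqd-\p_z(aq)|_{z=0}\andf\Om(t,\psi)\eqd\int_\psi^\infty b(t,\psi')\,d\psi'.
\end{equation}
Section \ref{sect6} contains two lower bounds for the primitive $\Om$. Here is the first one.

\begin{prop}\label{prop2}
Let $m\geq0$, and let the solution be attached for $0\leq t\leq T$. Then $b\geq0$ and $a=\ba(p)$,
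where $p(t,0)=0$, $p(t,+\infty)=+\infty$ and $0\leq\p_\psi p\leq1$. Furthermore,
\begin{equation}\label{lower}
\Om\geq\e e^{\s t}\,\bOm(p).
\end{equation}
If $m=0$, then
\begin{equation}\label{Blasius}
\e e^{\s T}(1-e^{-2T})\max g\leq2.
\end{equation}
\end{prop}

Using Lemma \ref{lem:eig}, we fix $p_*$ so large that
\begin{equation}\label{pstar}
\ba^2\geq3/4\andf\ba\,(\bOm'/\bOm)^2\geq2\quad\hbox{on }[p_*,\infty[.
\end{equation}
Let $\psi_*(t)$ be the largest $\psi$ such that $p(t,\psi)=p_*$. The second lower bound is needed only
in the critical case.

\begin{prop}\label{prop3}
Let $\s=0$. If the solution is global and $\inf_{t>0}\int_{\psi_*(t)}^\infty b^2\,d\psi>0$, then
$\Om(t,\psi_*(t)+8)$ is unbounded.
\end{prop}

In Section \ref{sect7}, we show that global existence forces an upper bound for the same quantity.

\begin{prop}\label{prop4}
Let $\be<1/2$. If the solution is global, then
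\begin{equation}\label{upper}
\Om(t,\psi_*(t)+L)\lesssim L^{2\be-1}\qquad\hbox{for all } t>0\hbox{ and }L\geq8.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm2}]
The assertion for $m=0$ follows from \eqref{Blasius}. Let now $m\leq m_c$, so that $\s\geq0$ and
$\be<1/4$, and suppose that a global attached solution exists. Since $p(t,\psi_*+8)\leq p_*+8$, the
bound \eqref{lower} gives
$$
\Om(t,\psi_*(t)+8)\geq2c_1e^{\s t}\with c_1\eqd\tfrac12\,\e\,\bOm(p_*+8).
$$
If $\s>0$, this contradicts \eqref{upper}. If $\s=0$, we use \eqref{upper} to choose $L_*\geq8$ such that
$\Om(t,\psi_*+L_*)\leq c_1$ for all $t>0$. Then $\int_{\psi_*}^{\psi_*+L_*}b\,d\psi\geq c_1$, and hence
$\int_{\psi_*}^\infty b^2\,d\psi\geq c_1^2/L_*$. Proposition \ref{prop3} now contradicts \eqref{upper}.
\end{proof}

It remains to prove Lemma \ref{lem:eig}. From \eqref{FS} and $f''>0$ we get, for $s>0$,
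\begin{equation}\label{prof}
f'''<0,\qquad 0<f''\leq\al e^{-F},\qquad \tfrac12sf'<f<sf'.
\end{equation}
In particular, $j\simeq\min(s,1)$, and $f'',f''',f''''$ are bounded. In the variable $\psi$, the function
$E\eqd\ba^2$ satisfies
\begin{equation}\label{eqE}
\ba E''+\psi E'+2\be(1-E)=0,\qquad 0<E'=2f''\leq2\al,\qquad E''\leq0.
\end{equation}
The next identity takes the place of the weighted Poincar\'e inequalities of \cite{IV,LZ,PZ}.

\begin{lem}\label{lem:Poin}
If $\phi\in H^1$ has compact support in $]0,\infty[$, then
\begin{equation}\label{Poin}
\int_0^\infty e^F|\phi'|^2\,ds=\int_0^\infty e^F\bigl(|\phi'+f\phi|^2+f'|\phi|^2\bigr)ds.
\end{equation}
If $\phi\in H^1_{\rm loc}(]0,\infty[)$ and $|\cdot|_A$ is the norm of $L^2([A,\infty[;e^Fds)$, then
\begin{equation}\label{Poin2}
|f\phi|_1\lesssim|\phi'|_{1/2}+|\phi|_{1/2}\andf|\phi'|_1\lesssim|\phi'+f\phi|_{1/2}+|\phi|_{1/2}.
\end{equation}
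\end{lem}

\begin{proof}
Expand the square and use $\int e^Ff(|\phi|^2)'=-\int e^F(f^2+f')|\phi|^2$ to get \eqref{Poin}. For
\eqref{Poin2}, apply \eqref{Poin} after multiplying $\phi$ by uniformly Lipschitz cut-off functions
which equal $1$ on $[1,N]$ and vanish outside $[\frac12,N+1]$, and let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:eig}]
{\it Step 1: the eigenfunction.} By \eqref{Poin}, the numerator in \eqref{deflam} controls
$\int e^Ff^2|g|^2$. Minimizing sequences are therefore compact in $L^2(e^Fds)$, and there is a smooth
positive solution $g$ of \eqref{eqg} with $g',fg\in L^2(e^Fds)$. The function $G\eqd g'+fg$ satisfies
$G'=-\nu f'g$, whence
\begin{equation}\label{Gid}
g'+fg=\nu\int_s^\infty f'g\,ds'.
\end{equation}
This is \eqref{eqOm}, because $\bOm'=-g$ and $\ba\bOm''=-g'$. A second integration gives
$\int fg=\nu\int sf'g$, so that $\frac12<\nu<1$ by \eqref{prof}.

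Since $G>0$, the function $e^Fg$ increases. Next, $W\eqd fG-f'g$ is integrable, vanishes at $0$, and
satisfies $W'=\bigl((1-\nu)ff'-f''\bigr)g$. The bracket increases from $-\al$ to $+\infty$. Hence $W$
first decreases and then increases to $0$. Thus $W<0$, which means that $e^Fg/f$ decreases. We obtain
\begin{equation}\label{gbound}
(e^Fg)(1)\leq e^Fg\leq(e^Fg)(1)\,f/f(1)\qquad\hbox{for } s\geq1.
\end{equation}
As $F\sim\psi^2/2$, this gives $\log\bOm\sim-\psi^2/2$. By \eqref{eqg}, $e^Fg'$ is strictly decreasing,
so that $g'$ changes sign exactly once. Beyond that point, \eqref{Gid} yields
$-\bOm'/\bOm\geq\nu/\psi$ and, since $W<0$ reads $\nu\psi\bOm<\ba g$, the stronger bound
$-\bOm'/\bOm\geq\nu\psi$ holds everywhere.

{\it Step 2: continuity.} Integrating \eqref{FS}, with and without the factor $f''$, we find
$$
\frac{\al^2}2=\int_0^\infty ff''^2\,ds+\frac{2\be}3\andf\al\geq\int_0^\infty ff''\,ds.
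$$
By concavity of $f'$, we have $ff''\leq f'^2\leq1$ and $f\geq f'^2/(2\al)$. Therefore
$\frac16\leq\al^2\leq2+\frac43\be$ and $f(1-f')\leq\al$. Let $\be_n\to\be$. By these bounds, every locally
uniform limit of the profiles $f_n$ solves \eqref{FS} with $0<f'<1$. Uniqueness gives $f_n\to f$ in
$C^2_{\rm loc}$. Along a subsequence, $\lam_n\to\lam_*$ and $g_n\to g_*\geq0$ locally uniformly, where
$g_*$ satisfies \eqref{gbound} and solves \eqref{eqg} with $\lam_*$. Then $e^Fg'$ and $e^Fg_*'$ grow at
most polynomially, and Green's formula gives $(\lam-\lam_*)\int e^Ff'gg_*=0$. Hence $\lam_*=\lam$.

{\it Step 3: monotonicity.} Let $\be_1<\be_2$, and index all objects accordingly. By Step 1, there is
$\psi_0>0$ such that $\bOm_1''$ has the sign of $\psi-\psi_0$. Choose $\tau>0$ so that
$\tilde a(\psi)\eqd\tau\ba_2(\psi/\sqrt\tau)$ equals $\ba_1$ at $\psi_0$. This is possible since
$\ba_2\simeq\min(\sqrt\psi,1)$. By \eqref{eqE}, the function $\Theta\eqd\tilde a^2-E_1$ satisfies
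$$
\tilde a\Theta''+\psi\Theta'+\Bigl(\frac{E_1''}{\tilde a+\ba_1}-2\be_2\Bigr)\Theta=-N
\with N\eqd2\be_2(\tau^2-E_1)-2\be_1(1-E_1).
$$
Thus $N\leq0$ at a non-positive interior local minimum of $\Theta$, and $N\geq0$ at a non-negative
interior local maximum. As $N$ is strictly decreasing, no such minimum lies to the left of such a
maximum. Note that $\Theta(0)=\Theta(\psi_0)=0$ and $\Theta(\infty)=\tau^2-1$. If $\tau\geq1$, then $N>0$
and $\Theta$ has a non-positive interior minimum, which is impossible. So $\tau<1$. A negative value of
$\Theta$ in $]0,\psi_0[$, or a positive value in $]\psi_0,\infty[$, would now produce a non-positive
minimum followed by a non-negative maximum. Hence $(\tilde a-\ba_1)\bOm_1''\leq0$ everywhere.

Let $\tilde\Om(\psi)\eqd\bOm_2(\psi/\sqrt\tau)$ and $\mathcal W\eqd\tilde\Om'\bOm_1-\tilde\Om\bOm_1'$.
By \eqref{eqOm}, $\mathcal W(0)=0$ and
$$
\tilde a\mathcal W'+\psi\mathcal W=(\nu_1-\nu_2)\tilde\Om\bOm_1-(\tilde a-\ba_1)\bOm_1''\tilde\Om.
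$$
If $\nu_1\geq\nu_2$, then $\mathcal W\geq0$ and $\tilde\Om/\bOm_1$ is non-decreasing. But this quotient
tends to $0$, by Step 1 and $\tau<1$. Therefore $\nu_1<\nu_2$.
\end{proof}

\section{Functional framework and technical lemmas}\label{sect3}

The power $\frac32$ in the norm of $X$ is chosen so that $Y\subset L^\infty$, $1/j$ belongs locally to
$X$, and $\cI$ is bounded from $X$ to $L^\infty$. We shall use Hardy's inequality
\begin{equation}\label{Hardy}
\int_0^1s^{-k}|K|^2\,ds\leq C_k\int_0^1s^{2-k}|K'|^2\,ds\qquad\hbox{if } k>1\hbox{ and }K(0)=0.
\end{equation}

\begin{lem}\label{lem:ineq}
The following inequalities hold:
\begin{subequations}
\begin{gather}
\|e^{F/2}\phi\|_{L^\infty}\lesssim\|\phi\|_Y,\qquad
\|\phi'\|_{L^\infty}^2\lesssim\|\phi\|_Y\|\phi\|_Z,\label{i1}\\
\|(1+f)j^{-1}(\phi,\phi')\|_X\lesssim\|\phi\|_Z,\label{i2}\\
\|j^{-1}\phi'\vp'\|_X\lesssim\|\phi\|_Y\|\vp\|_Z+\|\phi\|_Z\|\vp\|_Y,\label{i3}\\
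\|j^{-2}K\|_X\lesssim\|j^{-1}(K,K')\|_X\quad\hbox{if } K(0)=0,\label{i4}\\
\|f''j^{-2}\cI G\|_X\lesssim\|G\|_X,\qquad
\|j^{-1}\phi'\,\cI G\|_X\lesssim\|\phi\|_Y\|G\|_X.\label{i5}
\end{gather}
\end{subequations}
The maps $\phi\mapsto\phi/j$ and $\phi\mapsto\phi'/j$ are compact from $Z$ to $X$.
\end{lem}

\begin{proof}
Since $s^{-1/2}$ is integrable at $0$, we have $\int_0^1|\phi'|\lesssim\|\phi\|_Y$. On $[1,\infty[$, the
$L^1$ norm of $(e^F|\phi|^2)'$ is $O(\|\phi\|_Y^2)$ by \eqref{Poin2}. Also,
$|\phi'|^2\leq2\|j^{1/4}\phi'\|_{L^2}\|j^{-1/4}\phi''\|_{L^2}$. This proves \eqref{i1}. The bound
\eqref{i2} follows from \eqref{i1} on $[0,1]$ and from \eqref{Poin2} on $[1,\infty[$. Next,
$$
\|j^{-1}\phi'^2\|_X^2\lesssim\|\phi'\|_{L^\infty}^4+\|\phi'\|_{L^\infty}^2\|\phi\|_Y^2
\lesssim\|\phi\|_Y^2\|\phi\|_Z^2,
$$
and the Cauchy--Schwarz inequality gives \eqref{i3}. Inequality \eqref{i4} is \eqref{Hardy} with
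$k=\frac52$. For \eqref{i5}, observe that $|\cI G|\lesssim j^{3/4}\|G\|_X$. This gives the second bound
and, with \eqref{prof}, the part $s\geq1$ of the first. The part $s\leq1$ is \eqref{Hardy} for
$K=\cI G$. Finally, a bounded subset of $Z$ is relatively compact in $C^1([0,A])$ for each $A$, and the
tails are uniformly small by \eqref{i2}.
\end{proof}

Let $T$ and $S$ be as in Proposition \ref{prop1}. For $0\leq n<T$, set $I_n\eqd[n,n+1]$ and
\begin{equation}\label{defd}
d_n\eqd S^{-1}e^{\s n/2},\qquad\hbox{so that}\quad\sum_nd_n=1.
\end{equation}
The loss of analytic radius $\theta$ and the phase $\Phi$ are defined by
\begin{equation}\label{defPhi}
\theta(0)=0,\qquad\dot\theta=d_n\ \hbox{ on } I_n,\qquad\Phi(t,\xi)\eqd\frac\de6\bigl(5-\theta(t)\bigr)|\xi|.
\end{equation}
We let $\dot\theta$ behave like the square root of the expected size of $q$, because the equation for
$r$ contains $\p_zq$ in a linear term.

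Fix a smooth function $\omega(t)$, positive for $t>0$ and equal to $1$ for $t\geq1$, with
$\omega(0)=\omega'(0)=0$. The vector field $\Gamma\eqd\omega(t)\p_t$ serves to obtain classical solutions
for $t>0$. For $B\in\{X,Y,Z\}$ and $k\in\{2,\infty\}$, put
$$
[\phi]_{n,k,B}\eqd\sum_{i=0}^1\sum_{\xi\in\Z}\|e^{\Phi(\cdot,\xi)}\Gamma^i\hat\phi(\xi)\|_{L^k(I_n;B)}.
$$
We work in the complex Banach spaces $\cF_n$ and $\cE_n$ with norms
$$
\|G\|_{\cF_n}\eqd[G]_{n,2,X},\qquad
\|\phi\|_{\cE_n}\eqd[\phi]_{n,\infty,Y}+[\phi]_{n,2,Z}+\|\p_t\phi\|_{\cF_n}+d_n\|\p_z\phi\|_{\cF_n}.
$$
All constants below are independent of $n$ and $T$.

\begin{lem}\label{lem:prod}
One has
\begin{gather*}
\|\phi\vp\|_{\cE_n}+\|j^{-1}\p_s\phi\,\p_s\vp\|_{\cF_n}\lesssim\|\phi\|_{\cE_n}\|\vp\|_{\cE_n},\\
\|\phi G\|_{\cF_n}+\|j^{-1}\p_s\phi\,\cI G\|_{\cF_n}\lesssim\|\phi\|_{\cE_n}\|G\|_{\cF_n}.
\end{gather*}
\end{lem}

\begin{proof}
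By \eqref{i1} and \eqref{i3}, we have $\|\phi G\|_X\lesssim\|\phi\|_Y\|G\|_X$,
$\|\phi\vp\|_Y\lesssim\|\phi\|_Y\|\vp\|_Y$ and
$\|\phi\vp\|_Z\lesssim\|\phi\|_Y\|\vp\|_Z+\|\phi\|_Z\|\vp\|_Y$. Apply these bounds, \eqref{i3} and
\eqref{i5} to each pair of Fourier coefficients, taking the $Y$ norms in $L^\infty(I_n)$. We conclude by
the Leibniz rule for $\p_t,\p_z,\Gamma$ and by $\Phi(t,\xi+\xi')\leq\Phi(t,\xi)+\Phi(t,\xi')$.
\end{proof}

\section{Analytic estimates for the linearized system}\label{sect4}

Insert $a=je^r$ and $\p_\psi=j^{-1}\p_s$ in \eqref{eqs1} and use \eqref{FS}. With subscripts denoting
derivatives, the system becomes $A_1=A_2=0$, where
\begin{equation}\label{eqs2}
\begin{aligned}
A_1&\eqd r_t+qr_z+\frac Vj\Bigl(r_s+\frac{f''}j\Bigr)-\frac fjr_s-\frac{e^r}j(r_{ss}+2r_s^2)-\frac{K_1}{j^2},\\
A_2&\eqd q_t+qq_z+\frac Vjq_s-\frac fjq_s-(2-\be)q-\frac{e^r}j(q_{ss}+3r_sq_s)-\frac{K_2}{j^2},\\
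K_1&\eqd3f''e^rr_s+f'''(e^r-1)+\be(e^{-2r}-1),\qquad K_2\eqd2f''e^rq_s-\be e^{-2r}q.
\end{aligned}
\end{equation}
The linear parts of $A_1$ and $A_2$ are $r_t-L_1r-f''j^{-2}\cI q_z$ and $q_t-L_2q$, where
\begin{gather*}
L_1\eqd M_3-\frac{2\be-f'''}{j^2},\qquad L_2\eqd M_2-\frac\be{j^2}+2-\be,\\
M_h\phi\eqd\frac1j\Bigl(\phi''+\Bigl(\frac{hf''}j+f\Bigr)\phi'\Bigr).
\end{gather*}
Since $f'''(0)=-\be$, the bounds \eqref{i2} and \eqref{i4} show that $M_h:Z_0\to X$ and $L_k:Z_k\to X$
are bounded, where
$$
Z_0\eqd\{\phi\in Z:\phi'(0)=0\},\qquad Z_k\eqd\{\phi\in Z:k\al\phi'(0)=\be\phi(0)\}\quad(k=1,2).
$$

\begin{lem}\label{lem:semi}
The operator $L_k$ with domain $Z_k$ generates an analytic semigroup on $X$, and
$(X,Z_k)_{\frac12,2}=Y$. Moreover,
\begin{equation}\label{semi}
\|e^{tL_1}\|_{X\to X}\lesssim e^{-2\be t}\andf\|e^{tL_2}\|_{X\to X}\lesssim e^{\s t}.
\end{equation}
\end{lem}

\begin{proof}
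Let $\Lambda$ be the self-adjoint operator in $X$ associated with the form $\|\cdot\|_Y^2$. Integration by
parts shows that $Z_0\subset D(\Lambda)$ and $\Lambda=1-M_{1/2}$. Conversely, if $\phi\in D(\Lambda)$, then
$$
K\eqd j^{\frac12}e^F\phi'=\int_0^sj^{\frac32}e^FM_{1/2}\phi\,ds'.
$$
By \eqref{Hardy} with $k=\frac72$, the function $\phi'/j^2$ belongs to $X$ near $0$, and then so does
$\phi''/j$. At infinity we apply the second inequality of \eqref{Poin2} to $\phi'$. Hence
$D(\Lambda)=Z_0$, $\|\Lambda\phi\|_X\simeq\|\phi\|_Z$ and $(X,Z_0)_{\frac12,2}=Y$.

For $h\in\{2,3\}$ and $\phi\in Z_0$, we have
$$
\re\bigl((M_h-M_{1/2})\phi\,\big|\,M_{1/2}\phi\bigr)_X
=\frac{2h-1}4\int_0^\infty f''j^{-\frac52}e^{-F}(|K|^2)'\,ds\geq0.
$$
Indeed, the weight is positive and decreasing, and $K=o(s^{5/4})$ at $0$. It follows that, for
$\re\zeta$ large enough,
$$
\re\bigl((\zeta-M_h)\phi\,\big|\,\Lambda\phi\bigr)_X
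\geq\re\zeta\,\|\phi\|_Y^2+\|M_{1/2}\phi\|_X^2-C\|\phi\|_Z\|\phi\|_X\geq c\|\phi\|_Z^2.
$$
As $\Lambda$ maps $Z_0$ onto $X$, the Lax--Milgram theorem shows that $\zeta-M_h:Z_0\to X$ is invertible,
with uniformly bounded inverse. The equation then gives $\|(\zeta-M_h)^{-1}\|_{X\to X}\lesssim|\zeta|^{-1}$
on a right half-plane. So $M_h$ generates an analytic semigroup.

Let $e_k(s)$ be smooth and positive, equal to $1$ for $s\geq1$, with $k\al e_k'(0)=\be e_k(0)$.
Multiplication by $e_k$ is an automorphism of $X$ and $Y$, and it maps $Z_0$ onto $Z_k$. The terms of
order $j^{-2}$ cancel at $s=0$ in the conjugated operator, so that
$$
e_k^{-1}L_k(e_k\phi)=M_{4-k}\phi+j^{-1}(c_1\phi'+c_2\phi)\with c_1,c_2\in L^\infty.
$$
By Lemma \ref{lem:ineq}, the perturbation is relatively compact, hence of relative bound zero. Thus $L_k$
generates an analytic semigroup with compact resolvent, and $(X,Z_k)_{\frac12,2}=Y$.

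On $Z_k$, the operator $L_k$ is symmetric for the scalar product of $L^2(j^{5-k}e^Fds)$. Its eigenvalues
are therefore real and have no Jordan blocks. If $L_1\phi=\zeta\phi$, then
$$
\zeta\int_0^\infty j^4e^F|\phi|^2\,ds=-\int_0^\infty e^F\bigl(j^3|\phi'|^2+(2\be-f''')j^2|\phi|^2\bigr)ds,
$$
so that $\zeta\leq-2\be$. If $L_2\phi=\zeta\phi$, then by \eqref{FS} the function $\tilde g=j\phi$ solves
$\tilde g''+f\tilde g'+(2-2\be-\zeta)f'\tilde g=0$ with $\tilde g(0)=0$. By \eqref{deflam}, $\zeta\leq\s$.
Splitting off the finite dimensional top eigenspace, we obtain \eqref{semi}.
\end{proof}

We recall the maximal regularity theorem of de Simon \cite{dS}, together with the trace theorem. Let $L$
generate an analytic semigroup on a Hilbert space $X$. If $G\in L^2(0,2;X)$ and
$\phi(0)\in Y=(X,D(L))_{\frac12,2}$, then the solution of $\p_t\phi=L\phi+G$ satisfies
\begin{equation}\label{MR}
\|\phi\|_{H^1(0,2;X)\cap L^2(0,2;D(L))\cap C([0,2];Y)}\leq C\bigl(\|\phi(0)\|_Y+\|G\|_{L^2(0,2;X)}\bigr).
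\end{equation}

\begin{lem}\label{lem:lin}
Let $\mu_1=-2\be$ and $\mu_2=\s$. The $Z_k$-valued solution of $\p_t\phi=L_k\phi+G$, $\phi(0)=\phi_0$,
satisfies
\begin{equation}\label{lin}
\|\phi\|_{\cE_n}\lesssim e^{\mu_kn}\|\phi_0\|_\de+\sum_{l=0}^ne^{\mu_k(n-l)}\|G\|_{\cF_l},
\end{equation}
and $\hat\phi,\Gamma\hat\phi$ are continuous in $t$ with values in $Y$. The same holds if $\Phi$ is
replaced by $\Phi-\de|\xi|/6$.
\end{lem}

\begin{proof}
Fix $\xi$, and let $\vp\eqd e^\Phi\hat\phi$, $H\eqd e^\Phi\hat G$ and $\varkappa\eqd-\p_t\Phi$. Then
$\p_t\vp+\varkappa\vp=L_k\vp+H$, and $\varkappa=\varkappa_n\eqd\de d_n|\xi|/6$ on $I_n$. Since
$\varkappa_{n-1}\simeq\varkappa_n$, Duhamel's formula and \eqref{semi} give, for $t\in I_n$,
$$
\|\vp(t)\|_X\lesssim e^{\mu_kt}\|\vp(0)\|_X
+\int_0^te^{\mu_k(t-t')}e^{-c\varkappa_n\min(t-t',1)}\|H(t')\|_X\,dt'.
$$
Multiply by $1+\varkappa_n$. For $t-t'\leq1$ we use Young's inequality, and for $t-t'\geq1$ we use
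$\varkappa_ne^{-c\varkappa_n}\lesssim1$. As $(1+\varkappa_n)e^{\Phi(0,\xi)}\leq e^{\de|\xi|}$, we get
$$
(1+\varkappa_n)\|\vp\|_{L^2(I_n;X)}\lesssim e^{\mu_kn}e^{\de|\xi|}\|\hat\phi_0\|_X
+\sum_{l=0}^ne^{\mu_k(n-l)}\|H\|_{L^2(I_l;X)}.
$$
Now regard $\varkappa\vp$ as a source term. Apply \eqref{MR} on $I_0$ if $n=0$, and on $I_{n-1}\cup I_n$
after a cut-off in time if $n\geq1$. Summing over $\xi$, we obtain the part $i=0$ of \eqref{lin}.

The function $\omega\hat\phi$ has zero initial value and source $\omega\hat G+\omega'\hat\phi$. This source
belongs locally to $H^1_t(X)$ and vanishes at $t=0$. Differentiating Duhamel's formula, we see that
$\Gamma\hat\phi$ has the regularity in \eqref{MR} and solves
$$
\p_t\Gamma\hat\phi=L_k\Gamma\hat\phi+\Gamma\hat G+\omega'\p_t\hat\phi,\qquad\Gamma\hat\phi|_{t=0}=0.
$$
The last source term is supported in $I_0$ and has just been estimated. Since
$\Gamma\p_t=\p_t\Gamma-\omega'\p_t$, the part $i=1$ follows from the part $i=0$. The proof for the lower
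phase is identical.
\end{proof}

\section{Analytic estimates of $(r,q)$}\label{sect5}

In this section we prove Proposition \ref{prop1}. For $r,q\in Z$, the terms $K_i/j^2$ in \eqref{eqs2}
belong to $X$ if and only if $K_1=K_2=0$ at $s=0$, that is,
\begin{equation}\label{Robin}
3\al r_s=\be(1-e^{-3r})\andf2\al q_s=\be e^{-3r}q\qquad\hbox{at } s=0.
\end{equation}
We first make these conditions linear. Take $\chi\in C_c^\infty([0,\infty[)$ with $\chi(0)=0$ and
$\chi'(0)=1$, and substitute
\begin{equation}\label{sub}
r=R+\frac{\be\chi(s)}{3\al}\bigl(1-3R-e^{-3R}\bigr),\qquad
q=Q+\frac{\be\chi(s)}{2\al}\bigl(e^{-3R}-1\bigr)Q.
\end{equation}
Then \eqref{Robin} holds if and only if $(R,Q)\in Z_1\times Z_2$. The map \eqref{sub} is tangent to the
identity at $0$. It is therefore invertible near $0$ in the algebras defined by $\|\cdot\|_\de$ and
$\|\cdot\|_{\cE_n}$. In particular, it determines data with $\|(R_0,Q_0)\|_\de\lesssim\e$. Let $-N_i$ be
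the difference between $A_i$, as a function of $(R,Q)$, and its linear part. We have to solve
\begin{equation}\label{eqs3}
\left\{\begin{array}{l}
\p_tR-L_1R=f''j^{-2}\cI\p_zQ+N_1(R,Q),\\
\p_tQ-L_2Q=N_2(R,Q),\qquad(R,Q)|_{t=0}=(R_0,Q_0).
\end{array}\right.
\end{equation}
Let $\mathcal X_n$ be the space of pairs $(R,Q)\in\cE_n^2$ with values in $Z_1\times Z_2$, normed by
$d_n^{-1}\|R\|_{\cE_n}+d_n^{-2}\|Q\|_{\cE_n}$.

\begin{lem}\label{lem:nl}
The map $(d_n^{-2}N_1,d_n^{-3}N_2):\mathcal X_n\to\cF_n^2$ vanishes at $0$. On the ball of radius
$\rho\leq\frac12$, its Lipschitz constant is $O(\rho)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:prod}, the functions $r$, $e^r-1$, $e^{-2r}-1$ and $q$ depend holomorphically on
$(R,Q)\in\cE_n^2$. The first three depend on $R$ only, and $q$ is linear in $Q$. By Lemma \ref{lem:prod}
and \eqref{i2}, $K_i/j$ and $\p_sK_i/j$ are holomorphic with values in $\cF_n$. On $\mathcal X_n$ we have
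$K_i|_{s=0}=0$, so the same is true of $K_i/j^2$ by \eqref{i4}. The other terms of \eqref{eqs2} are
covered directly by Lemma \ref{lem:prod}, \eqref{i2} and \eqref{i5}.

Write $A_i=A_i^0+A_i^1$, where $A_i^1$ collects the terms containing $\p_z$ or $V$. Then $A_1^0$ does not
depend on $Q$, the maps $A_2^0$ and $A_1^1$ are linear in $Q$, and $A_2^1$ is quadratic in $Q$. For
$\|R\|_{\cE_n}\leq2$, the estimates just quoted give
\begin{gather*}
\|A_1^0\|_{\cF_n}\lesssim1,\qquad\|A_2^0\|_{\cF_n}\lesssim\|Q\|_{\cE_n},\\
\|A_1^1\|_{\cF_n}\lesssim d_n^{-1}\|Q\|_{\cE_n},\qquad\|A_2^1\|_{\cF_n}\lesssim d_n^{-1}\|Q\|_{\cE_n}^2.
\end{gather*}
By Cauchy's inequalities in $R$, we deduce for $\|R\|_{\cE_n}\leq1$ that
\begin{gather*}
\|N_1\|_{\cF_n}\lesssim\|R\|_{\cE_n}^2+d_n^{-1}\|R\|_{\cE_n}\|Q\|_{\cE_n},\\
\|N_2\|_{\cF_n}\lesssim\|R\|_{\cE_n}\|Q\|_{\cE_n}+d_n^{-1}\|Q\|_{\cE_n}^2.
\end{gather*}
Hence the map in the statement is holomorphic and uniformly bounded on the unit ball of $\mathcal X_n$,
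and it vanishes to second order at $0$. A second use of Cauchy's inequalities ends the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
{\it Existence.} Consider the pairs $(R,Q)$ such that $\sup_{n<T}\|(R,Q)\|_{\mathcal X_n}\leq\rho$, where
$\rho\leq\frac12$. Given such a pair, let $(\tilde R,\tilde Q)$ solve the triangular linear system
\eqref{eqs3} with the given sources $N_i(R,Q)$. Lemmas \ref{lem:lin} and \ref{lem:nl}, together with
$e^{\s(n-l)}d_l^2=d_n^2$ and $\sum d_l=1$, give
$$
\|\tilde Q\|_{\cE_n}\lesssim\e e^{\s n}+\rho^2\sum_{l\leq n}e^{\s(n-l)}d_l^3\leq d_n^2(S^2\e+\rho^2).
$$
By \eqref{i5}, $\|f''j^{-2}\cI\p_z\tilde Q\|_{\cF_l}\lesssim d_l^{-1}\|\tilde Q\|_{\cE_l}$. Using \eqref{gap}
and $S\geq1$, we infer
$$
\|\tilde R\|_{\cE_n}\lesssim\e e^{-2\be n}+(S^2\e+\rho^2)\sum_{l\leq n}e^{-2\be(n-l)}d_l
\lesssim d_n(S^2\e+\rho^2).
$$
The same computation for differences shows that $(R,Q)\mapsto(\tilde R,\tilde Q)$ has Lipschitz constant
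$O(\rho)$. Take $\rho=C_1S^2\e$, with $C_1$ large and then $c_0$ small. The map is a contraction which
preserves real functions. Its fixed point gives an analytic solution of \eqref{eqs1}.

{\it The bound.} We have $\|Q\|_{\cE_n}+\|N_1\|_{\cF_n}\lesssim\rho d_n^2\lesssim\e e^{\s n}$. Lower the phase
to $\Phi-\de|\xi|/6\geq\de|\xi|/2$. In the new norms, the whole right-hand side of the first equation of
\eqref{eqs3} is $O(\e e^{\s n})$. By Lemma \ref{lem:lin} and \eqref{gap}, so is $R$. Together with
\eqref{sub}, this gives $\|(r,q)(t)\|_{\de/2}\lesssim\e e^{\s t}$.

{\it Return to \eqref{Pr}.} For $t>0$, the functions $r,q$ and all their $z$ derivatives belong locally to
$H^1_t(Z)\cap C^1_t(Y)$, thanks to $\Gamma$. They are thus $C^1$ up to $s=0$. By \eqref{eqs2}, $jr_{ss}$,
$jq_{ss}$ and their $z$ derivatives are continuous up to $s=0$. Define $u,w$ by \eqref{change}, and set
$$
y\eqd\frac{x^{1-\ka}}{\sqrt\ka}\int_0^se^{-r}\,ds',\qquad v\eqd\frac{\ka u}x\,Dy.
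$$
The map $(t,s,z)\mapsto(x,y,z)$ is a $C^1$ diffeomorphism for $t>0$, and \eqref{chain} holds. Since
$aD=a\p_t+aq\p_z+e^r(V-f)\p_s$, the function $v$ is $C^1$ in $s$ and vanishes at $s=0$. The field
$(u,v,w)$ is divergence free, because $\frac{\ka u}x\,dx\,dy\,dz=\ka^{-1/2}e^t\,dt\,d\psi\,dz$ and
$e^t(1,V-\psi,q)$ is divergence free in $(t,\psi,z)$. So \eqref{Pr} holds. The bounds in Definition
\ref{def2} follow from \eqref{i1}.

{\it Uniqueness.} Let a second analytic solution agree with ours on $[0,t_0]$. On $[t_0,t_0+\tau]$, use the
norms of Section \ref{sect3} without $\Gamma$, with $d_n$ replaced by $1$ and $\Phi$ by
$(\de'+t_0-t)|\xi|$. Here $\tau<\de'$, and $\de'$ is less than half of both radii of analyticity. Lemmas
\ref{lem:prod} and \ref{lem:nl}, and Lemma \ref{lem:lin} with zero initial value, hold with constants
independent of $\de'$ and $\tau$. By \eqref{eqs2}, the second solution has $K_i/j^2\in L^2_t(X)$, so that it
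satisfies \eqref{Robin}. As $\tau\to0$, the norms of both solutions tend to
$\|(r,q)(t_0)\|_{\de'}\lesssim\rho$, by dominated convergence. For small $\tau$ we may thus invert
\eqref{sub}, and the contraction estimate shows that the two solutions agree on $[t_0,t_0+\tau]$.
\end{proof}

\section{Lower bounds for the primitive function $\Om$}\label{sect6}

This section contains the proofs of Propositions \ref{prop2} and \ref{prop3}. We fix an attached solution
satisfying \eqref{data}. On the plane $z=0$, we set
$$
\cP\eqd\p_t+(V-\psi)\p_\psi-a\p_\psi^2\andf\cD\eqd\cP-a_\psi\p_\psi.
$$
We use the maximum principle in the following form. Let $\Theta$ be continuous on
$[t_0,t_1]\times[K,\infty[$, non-negative on the parabolic boundary, and such that
$\liminf_{\psi\to\infty}\Theta\geq0$ uniformly in $t$. If $\cP\Theta\geq c\Theta$ or $\cD\Theta\geq c\Theta$
classically for $t>t_0$, $\psi>K$, where the function $c$ is bounded above, then $\Theta\geq0$. To see
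this, consider a negative minimum of $e^{-Ct}\Theta$ with $C>\sup c$.

\begin{lem}\label{lem:plane}
On $z=0$, one has $q=0$, $b\geq0$, $V=\int_0^\psi b/a\,d\psi'$ and
\begin{equation}\label{plane}
\cP(a^2)=2\be(1-a^2),\qquad\cD b=(2-2\be)b+b^2/a.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eqs1}, $W\eqd aq$ satisfies $\cD W=(2-2\be-\p_zW/a)W$ on each plane $z={\rm const}$. The
coefficient is bounded by Definition \ref{def2}. As $W$ vanishes initially on $z=0$, it vanishes on this
plane. The formula for $V$ and the equation for $a^2$ follow. Dividing the equation for $W$ by $z$ and
letting $z\to0$, we get the equation for $b$. Finally, $b\geq0$ by the maximum principle.
\end{proof}

In particular, $V$ is non-negative and non-decreasing in $\psi$. On bounded time intervals, it is bounded
and Lipschitz in $\psi$. The next lemma says that a converging cross flow flattens the profile.

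\begin{lem}\label{lem:p}
One has $a\leq\ba$. The function $p\eqd\ba^{-1}(a)$ satisfies $0\leq p_\psi\leq1$ and
\begin{equation}\label{eqp}
\cP p=-p\,p_\psi^2+\frac{2\be(1-E(p))}{E'(p)}\,(1-p_\psi^2).
\end{equation}
In particular, $0\leq aa_\psi\leq\al$.
\end{lem}

\begin{proof}
We work on $[0,T]$. For a constant $K\geq0$ and $\psi\geq K$, let $\Theta\eqd a^2-E(\psi-K)$. By
\eqref{eqE} and \eqref{plane},
$$
\cP\Theta=(K-V)E'(\psi-K)+\Bigl(\frac{E''(\psi-K)}{a+\ba(\psi-K)}-2\be\Bigr)\Theta.
$$
The choices $K=0$ and $K=\sup V$ give $a\leq\ba$ and $\psi-\sup V\leq p\leq\psi$. Inserting $a^2=E(p)$ in
\eqref{plane} and using \eqref{eqE}, we obtain \eqref{eqp}.

For $\eta>0$ and $0\leq\psi_1\leq\psi_2$, let now
$$
\Theta(t,\psi_1,\psi_2)\eqd p(t,\psi_2)-p(t,\psi_1)-(1+\eta)\psi_2+\psi_1.
$$
This function is non-positive if $t=0$, if $\psi_1=0$, if $\psi_1=\psi_2$, or if $\eta\psi_2\geq\sup V$. At a
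positive maximum, we would have $p_\psi(\psi_1)=1$, $p_\psi(\psi_2)=1+\eta$ and
$p_{\psi\psi}(\psi_2)\leq0\leq p_{\psi\psi}(\psi_1)$. Then \eqref{eqp} would give
$$
0\leq\p_t\Theta\leq-\Theta-(1+\eta)V(\psi_2)+V(\psi_1)<0.
$$
Hence $\Theta\leq0$, and letting $\eta\to0$ gives $p_\psi\leq1$.

Likewise, let $\Theta\eqd a^2(t,\psi_1)-a^2(t,\psi_2)$. If $e^{-t}\Theta$ had a positive supremum, it would be
attained with $t>0$ and $0<\psi_1<\psi_2$, since $a\leq1$ and $a\to1$ uniformly. At that point,
\eqref{plane} would give $\Theta\leq\p_t\Theta\leq-2\be\Theta$, which is absurd. So $p_\psi\geq0$. The last
assertion follows from $2aa_\psi=E'(p)p_\psi$.
\end{proof}

When $\be>0$, the last term of \eqref{eqp} prevents a direct comparison of $b$ with the eigenfunction $g$,
which is not monotone. This difficulty disappears at the level of primitives.

\begin{lem}\label{lem:Om}
The function $\Om$ satisfies $\p_\psi\Om|_{\psi=0}=0$ and
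\begin{equation}\label{eqOm2}
\cP\Om=(1-2\be)\Om+2\int_\psi^\infty\frac{b^2}a\,d\psi'.
\end{equation}
For $0\leq\eta\leq\frac12$, the function $\vp_\eta\eqd\bigl(\bOm(p)/\bOm(0)\bigr)^{1+\eta}$ satisfies
$\p_\psi\vp_\eta|_{\psi=0}=0$ and
\begin{equation}\label{subsol}
\cP\vp_\eta\leq\bigl(\nu-\eta+2\eta\mathbf 1_{p\leq p_*}\bigr)\vp_\eta.
\end{equation}
\end{lem}

\begin{proof}
Since $V_\psi=b/a$, the equation for $b$ can be written
\begin{equation}\label{cons}
\p_tb+\p_\psi\bigl((V-\psi)b\bigr)=\p_\psi(a\p_\psi b)+(1-2\be)b+2b^2/a.
\end{equation}
Integrate it over $[\psi,\infty[$ against a cut-off at scale $N$, and move all derivatives onto the cut-off.
The resulting error terms vanish as $N\to\infty$, because $b=O(\psi^{-2})$ and $a_\psi$ is bounded at
infinity. This gives \eqref{eqOm2}.

By Lemma \ref{lem:p}, $\cP p\geq-p\,p_\psi^2$. Hence, for any decreasing $C^2$ function $\phi$ on
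$]0,\infty[$,
$$
\cP\bigl(\phi(p)\bigr)\leq-p_\psi^2\bigl(\ba(p)\phi''(p)+p\,\phi'(p)\bigr).
$$
By \eqref{eqOm}, this yields
$$
\cP\vp_\eta\leq p_\psi^2\Bigl((1+\eta)\nu-\eta(1+\eta)\bigl[\ba\,(\bOm'/\bOm)^2\bigr](p)\Bigr)\vp_\eta.
$$
By \eqref{pstar} and $\nu<1$, the large bracket is at most $\nu-\eta+2\eta\mathbf 1_{p\leq p_*}$. This number
is positive and $p_\psi^2\leq1$, so \eqref{subsol} follows. The boundary conditions come from
$b|_{\psi=0}=0$ and $\bOm'(0)=0$.
\end{proof}

For $\cP$, the maximum principle remains valid on $\psi\geq0$ if the sign condition at $\psi=0$ is replaced
by $\p_\psi\Theta=0$. Indeed, add to $\Theta$ a small multiple of $e^{Ct}(1+e^{-\psi})$. This function is a
supersolution for large $C$, and the sum has no minimum at $\psi=0$.

\begin{proof}[Proof of Proposition \ref{prop2}]
The first assertions are contained in Lemmas \ref{lem:plane} and \ref{lem:p}. Since $\s+\nu=1-2\be$, Lemma
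\ref{lem:Om} with $\eta=0$ shows that $\e e^{\s t}\bOm(p)$ is a subsolution of \eqref{eqOm2}. At $t=0$, we
have $p=\psi$ and $b\geq\e g$. This proves \eqref{lower}.

Let now $\be=0$, and put $\bar g\eqd-\bOm'$, which is $g$ as a function of $\psi$. It solves
$(\ba\bar g')'+\psi\bar g'+\lam\bar g=0$. By \eqref{eqp}, $\cD(\bar g(p))=\lam p_\psi^2\,\bar g(p)$. As
$\s+\lam=2$, the function $\underline b\eqd\e e^{\s t}\bar g(p)$ satisfies $\cD\underline b\leq2\underline b$.
Let $k(t)\eqd\frac12(1-e^{-2t})$, so that $k'=1-2k$. The function $\tilde b\eqd b/(1+kb)$ is concave and
increasing in $b$, and $\cD b\geq2b+b^2$. Therefore
$$
\cD\tilde b\geq\frac{2b+(1-k')b^2}{(1+kb)^2}=2\tilde b.
$$
The maximum principle gives $\underline b\leq\tilde b\leq1/k$. Since $p(T,\cdot)$ takes all positive values,
this is \eqref{Blasius}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3}]
Let $c_2>0$ be the infimum in the statement. Here $\nu=1-2\be$, and $p\leq p_*$ means $\psi\leq\psi_*$. So
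\eqref{eqOm2} and $a\leq1$ give
$$
\cP\Om\geq\nu\Om+2c_2\mathbf 1_{p\leq p_*}.
$$
Let $M(t)\eqd\e\bOm(0)e^{\eta t}$. For small $\eta>0$, there is $t_\eta>0$ with $M(t_\eta)=c_2/\eta$. By
\eqref{subsol} and $\vp_\eta\leq1$, we have on $[0,t_\eta]$
$$
\cP(M\vp_\eta)\leq\nu M\vp_\eta+2c_2\mathbf 1_{p\leq p_*}.
$$
At $t=0$, $M\vp_\eta\leq\e\bOm\leq\Om$. Hence $\Om\geq M\vp_\eta$ on $[0,t_\eta]$, and
$$
\Om\bigl(t_\eta,\psi_*(t_\eta)+8\bigr)\geq\frac{c_2}\eta\Bigl(\frac{\bOm(p_*+8)}{\bOm(0)}\Bigr)^2.
$$
The right-hand side tends to infinity as $\eta\to0$.
\end{proof}

\section{A weighted estimate of $b$ for global solutions}\label{sect7}

We finally prove Proposition \ref{prop4}. There is no uniform bound for $V$, so we use a weight whose center
moves with the flow. Fix $t_0>0$ and $L\geq8$. Let $\ell(t)\eqd Le^{t_0-t}$, define $t_1$ by $\ell(t_1)=4$, and
let $\psi_c$ solve
$$
\dot\psi_c=V(t,\psi_c)-\psi_c,\qquad\psi_c(t_0)=\psi_*(t_0)+L.
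$$
Since $V\geq0$, we have $\psi_c\geq\ell$. The variable $\zeta\eqd(\psi-\psi_c)/\ell$ satisfies
\begin{equation}\label{zeta}
\bigl(\p_t+(V-\psi)\p_\psi\bigr)\zeta=\frac{V(t,\psi)-V(t,\psi_c)}\ell=\int_0^\zeta A\,d\zeta'
\with A\eqd\frac ba\geq0.
\end{equation}

\begin{lem}\label{lem:center}
For $t_0\leq t\leq t_1$ and $\psi\geq\psi_c(t)$, one has $a\geq4/5$.
\end{lem}

\begin{proof}
By \eqref{zeta} and $a\leq1$, the function $\frac14+\zeta^2+\ell^{-2}$ is a supersolution of $\cP$. By
\eqref{plane}, $1-a^2$ is a subsolution. The first function dominates the second wherever $\zeta\leq-1$, and
in particular at $\psi=0$. At $t=t_0$, it also dominates it for $\zeta\geq-1$, by \eqref{pstar}. The maximum
principle gives $1-a^2\leq\frac5{16}$ at $\psi=\psi_c$. We conclude by the monotonicity of $a$.
\end{proof}

\begin{lem}\label{lem:J}
Let $\vp(\zeta)\eqd(1+\zeta^2)^{-1}$, $\phi\eqd\tanh(\psi/\ell)\vp(\zeta)$ and
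$J(t)\eqd\int_0^\infty b\phi\,d\psi$. Then, on $[t_0,t_1]$,
\begin{equation}\label{Ric}
\dot J\geq\Bigl(1-2\be-\frac C\ell\Bigr)J+\frac{J^2}{6\pi\ell},
\end{equation}
where $C$ depends only on $m$.
\end{lem}

\begin{proof}
We test \eqref{cons} against $\phi$, using cut-offs at both ends. There is no contribution from the wall,
since $a,b=O(\sqrt\psi)$, $a_\psi=O(\psi^{-1/2})$ and $\phi=O(\psi)$. Thus
\begin{equation}\label{Jdot}
\dot J=(1-2\be)J+2\mathcal Q+\int_0^\infty b\bigl(\phi_t+(V-\psi)\phi_\psi\bigr)d\psi
+\int_0^\infty b\,(a\phi_\psi)_\psi\,d\psi,
\end{equation}
where $\mathcal Q\eqd\int_0^\infty\phi\,b^2/a\,d\psi$.

Consider the last integral. For $\psi\leq\psi_c$, both factors of $\phi$ increase, so that $\phi_\psi\geq0$ and
$\phi_{\psi\psi}\geq-C\phi/\ell^2$. For $\psi\geq\psi_c$, we have $\tanh(\psi/\ell)\geq\tanh1>\frac34$, so that
$|\phi_\psi|\leq C\phi/\ell$ and $|\phi_{\psi\psi}|\leq C\phi/\ell^2$. By Lemmas \ref{lem:p} and \ref{lem:center},
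$a_\psi\geq0$ everywhere and $a_\psi\leq\frac54\al$ for $\psi\geq\psi_c$. Hence
$(a\phi_\psi)_\psi\geq-C\phi/\ell$.

In the transport term, the derivative of $\tanh(\psi/\ell)$ has a non-negative contribution, because $V\geq0$.
Let $\varrho\eqd a\tanh(\psi/\ell)$, so that $\mathcal Q=\ell\int\vp\varrho A^2\,d\zeta$. By \eqref{zeta}, the
remaining contribution is $-\mathcal B$, where
$$
\mathcal B\eqd\ell\iint|\vp'(\zeta)|\,\varrho(\zeta)A(\zeta)A(\zeta')\,d\zeta'\,d\zeta
$$
and $\zeta'$ runs between $0$ and $\zeta$. The function $\varrho$ is non-decreasing, at most $1$, and at least
$\frac35$ for $\zeta\geq0$. Hence $\varrho(\zeta)\leq\frac53\varrho(\zeta')$ on the domain of integration, and
$$
\varrho(\zeta)A(\zeta)A(\zeta')\leq\tfrac12(\varrho A^2)(\zeta)+\tfrac56(\varrho A^2)(\zeta').
$$
For the first term we use $|\zeta\vp'|\leq2\vp$. For the second we integrate first in $\zeta$, which gives at
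most $\vp(\zeta')$. We obtain $\mathcal B\leq\frac{11}6\mathcal Q$. Finally, $\int\phi\,d\psi\leq\pi\ell$ and
$a\leq1$ imply $J^2\leq\pi\ell\mathcal Q$. Inserting these bounds in \eqref{Jdot} gives \eqref{Ric}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop4}]
We have $\int_{t_0}^{t_1}\ell^{-1}dt\leq\frac14$. By \eqref{Ric}, the function
$$
\tilde J\eqd J\exp\Bigl(-(1-2\be)(t-t_0)+C\int_{t_0}^t\ell^{-1}dt'\Bigr)
$$
satisfies $\frac d{dt}\tilde J\geq cL^{-1}e^{(2-2\be)(t-t_0)}\tilde J^2$. Since the solution is global,
$\tilde J$ stays finite up to $t_1=t_0+\log(L/4)$. This is possible only if
$$
J(t_0)\lesssim\frac L{(L/4)^{2-2\be}-1}\lesssim L^{2\be-1}.
$$
At $t=t_0$, we have $\phi\geq\frac38$ on $[\psi_*+L,\psi_*+2L]$. Therefore
$$
\int_{\psi_*(t_0)+L}^{\psi_*(t_0)+2L}b(t_0,\psi)\,d\psi\lesssim L^{2\be-1}.
$$
As $\be<\frac12$, we may sum this bound over $L,2L,4L,\dots$, which gives \eqref{upper}.
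\end{proof}

\end{document}
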